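\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tf}{\textsc{f}}
\newcommand{\ga}{\alpha}
\newcommand{\gl}{\lambda}
\newcommand{\go}{\omega}
\newcommand{\gp}{\varphi}
\newcommand{\gep}{\varepsilon}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title[Griffiths singularities in copolymer models]{Copolymers at selective interfaces:\\ Griffiths singularities in the localized phase}
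\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free energy of a disordered copolymer at the interface between two selective solvents is known to be infinitely differentiable in the localized phase. We show that in general it is not analytic there, so the critical curve is not the only singular set of the phase diagram. The charges are independent and identically distributed, there is no adsorption term, and the return exponent $\ga>0$ is arbitrary. We prove that:
\begin{enumerate}
\item for almost every charge distribution with $m\ge3$ atoms, the free energy is nowhere analytic in the part of the localized phase where the two extreme species are strongly selective, and an explicit threshold is given;
\item for a generic distribution with finite exponential moments, in the sense of Baire, it is nowhere analytic in the entire localized phase.
\end{enumerate}
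For Gaussian charges, by contrast, it is analytic in the entire localized phase. The proof shows that analyticity would force the law of a local order parameter to move at bounded speed when the parameters vary. We then exhibit rare stretches of charges that break this bound.
\\ \\ 2020 \textit{Mathematics Subject Classification: 60K35, 82B44, 60K37}
\\ \\ \textit{Keywords: Copolymers at Selective Interfaces, Disorder, Griffiths Singularities, Rare Stretches, Separately Analytic Functions}
\end{abstract}

\maketitle

\section{Introduction}

A copolymer is a chain made of several species of monomers. Suppose that it lies near the interface between two solvents and that each species favors one of them. The chain may follow the interface and cross it often, which serves most of its monomers, or it may escape into one solvent and gain entropy. In the directed model of Garel, Huse, Leibler and Orland \cite{GHLO}, the preference of each monomer is a quenched random \emph{charge}. The phase diagram of this model consists of a localized and a delocalized phase, separated by a critical curve \cite{Sinai,BdH}.

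Much of the mathematical work has gone into locating that curve. Bodineau, Giacomin, Lacoin and Toninelli \cite{BGLT}, whose paper is our starting point, bounded it from above by fractional moments and from below by steering the polymer through \emph{rare stretches} of atypical charges, refining \cite{BG}. Sharper results followed in \cite{T,CG,BdHO,BCPSZ}.

The importance of rare stretches raises a basic question about the phase diagram: is the critical curve the only place where the free energy is singular? Giacomin and Toninelli \cite{GTloc} proved that the free energy is $C^\infty$ in the localized phase, which excludes further transitions of finite order. But Griffiths \cite{Gr} discovered, for diluted ferromagnets, that rare regions can destroy analyticity, and such singularities are compatible with infinite differentiability \cite{DKP}. To our knowledge it has not been decided whether they occur for the copolymer.

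There are two difficulties. First, Griffiths' argument uses the Lee--Yang theorem to prevent the contributions of different rare regions from cancelling. No such theorem is available here, and for Gaussian charges the contributions do cancel (Proposition~\ref{th:gauss}). Second, a copolymer made of a single species is never localized. There is thus no homogeneous system in the localized phase around which one could expand.

We prove that Griffiths singularities are nevertheless the rule, and that they fill open regions of the phase diagram. The argument does not use the complex zeros of the partition function. It rests on the positivity of a probability measure on $[0,1]$, the law of the quenched probability that a given monomer lies below the interface.

\section{The model and the results}

\subsection{The copolymer model}
We use the generalized model of \cite{BGLT}. Let $K(\cdot)$ be a probability on $\N=\{1,2,\ldots\}$ such that, for some $\ga>0$ and $C_K>0$,
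\begin{equation}\label{eq:K}
K(n)>0\ \text{ for every } n,\qquad K(n)\stackrel{n\to\infty}{\sim}\frac{C_K}{n^{1+\ga}}.
\end{equation}
Under $\bP$, the set $\tau=\{0=\tau_0<\tau_1<\ldots\}$ is a renewal process with inter-arrival law $K(\cdot)$. Each excursion $(\tau_{j-1},\tau_j]$ is placed above or below the interface by an independent fair coin. We set $\Delta_n=1$ if the monomer $n$ belongs to a lower excursion, and $\Delta_n=0$ otherwise.

\begin{definition}\rm
Let $\cP$ be the set of laws $\mu$ on $\R$ such that $\int e^{k|x|}\mu(\dd x)<\infty$ for every $k\in\N$. Convergence in $\cP$ means weak convergence together with convergence of these integrals, which makes $\cP$ a Polish space. The \emph{charges} $\go_1,\go_2,\ldots$ are IID with law $\mu\in\cP$, and $\bbE$ is the expectation over them.
\end{definition}

For $\gl>0$ and $h\in\R$ the partition function is
\begin{equation}
Z_{N,\go}:=\bE\Big[\exp\Big(-2\gl\sum_{n=1}^N(\go_n+h)\Delta_n\Big);\,N\in\tau\Big].
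\end{equation}
We do not normalize the mean and the variance of $\go_1$. Changing them only amounts to a change of the variables $(\gl,h)$.

\subsection{The free energy and the phase diagram}
By super-additivity the free energy
\begin{equation}
\tf_\mu(\gl,h):=\lim_{N\to\infty}\frac1N\bbE\log Z_{N,\go}
\end{equation}
exists. Keeping only the trajectories made of one excursion, we see that it is at least $\max\{0,-2\gl(h+\bbE\go_1)\}$. The \emph{localized phase} is the open set
\begin{equation}
\cL_\mu:=\big\{(\gl,h):\ \tf_\mu(\gl,h)>\max\{0,-2\gl(h+\bbE\go_1)\}\big\}.
\end{equation}
For centered charges and $h\ge0$ this is the usual region $\{\tf_\mu>0\}=\{h<h_c(\gl)\}$.

\subsection{Regularity and a look at the literature}
The transition on the critical curve is at least of second order \cite{GTsm}. Inside $\cL_\mu$ the free energy is $C^\infty$. This was proved in \cite{GTloc} under a concentration assumption that covers bounded and Gaussian charges, and it holds for every $\mu\in\cP$ (Remark~\ref{rem:smooth}).

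Analyticity has been discussed mainly for the related pinning model. Kafri and Mukamel \cite{KM} predicted a Griffiths singularity in that model, and Giacomin and Greenblatt \cite{GG} established one in a simplified version of it. Giacomin and Zamparo \cite{GZ} proved that the pinning free energy is of class Gevrey-$3$ in the localized phase. This was extended to correlated Gaussian disorder in \cite{GLZ}.

\subsection{New results}

\subsubsection{Finitely many species}
Set
\begin{equation}\label{eq:A0}
A_0:=8\log\big(20/K(1)\big).
\end{equation}
For $\mu=\sum_{i=1}^mp_i\delta_{a_i}$, with $a_1<\ldots<a_m$ and all $p_i>0$, define
\begin{equation}
\cG_\mu:=\big\{(\gl,h)\in\cL_\mu:\ 2\gl(a_1+h)<-A_0,\ \ 2\gl(a_m+h)>A_0\big\}.
\end{equation}
Below, ``almost every'' refers to Lebesgue measure on the $2m-1$ parameters $(a,p)$.

\begin{theorem}\label{th:main}
Assume \eqref{eq:K}. Fix $m\ge3$ and a line in the $(\gl,h)$ plane parallel to one of the axes. For almost every law $\mu$ with $m$ atoms, the restriction of $\tf_\mu$ to this line is not analytic at any point of $\cG_\mu$.

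In particular, for almost every such $\mu$, the function $\tf_\mu$ is not analytic at any point of $\cG_\mu$.
\end{theorem}

The last conclusion is invariant under affine changes of the charges. It therefore holds also for almost every centered law of unit variance with $m$ atoms.

\begin{rem}\rm
The set $\cG_\mu$ is large. Localization requires charges of both signs, so $\cL_\mu\subset\{-a_m<h<-a_1\}$. Every $h$ in this interval satisfies $(\gl,h)\in\cG_\mu$ for large $\gl$, by \eqref{eq:L1} below. The theorem thus omits only two strips of width $A_0/(2\gl)$ at the edges of this interval.

The weights $p_1$ and $p_m$ may be arbitrarily small. By annealing, $\cL_\mu$ is contained in the set where both $\bbE e^{2\gl(\go_1+h)}$ and $\bbE e^{-2\gl(\go_1+h)}$ exceed $1$. Now fix any $\gl$, and add to a finitely supported law two distant atoms of sufficiently small mass. For the new law, and for nearby values of $(a,p)$, the whole section of $\cL_\mu$ at $\gl$ lies in $\cG_\mu$. Hence at every coupling there are bounded charges for which the singularities fill the localized phase up to the critical point.
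\end{rem}

\subsubsection{General charge distributions}

\begin{theorem}\label{th:generic}
Assume \eqref{eq:K}. There is a dense $G_\delta$ subset of $\cP$ such that, for every $\mu$ in it, $\tf_\mu$ is not analytic at any point of $\cL_\mu$.
\end{theorem}

Here is the idea behind both theorems. Let $\rho$ be the law, over the disorder, of the quenched probability that a given monomer lies below the interface. Adding a small concentration of a new species changes the free energy, to first order, by an integral transform of $\rho$. If the free energy were analytic for a positive measure set of laws, this would force $\rho$ to move at bounded speed as $h$ or $\gl$ varies (Section~\ref{sec:speed}). But a block of $\ell$ negative charges inside a very long stretch of positive ones crosses the interface all at once, within a window of parameters that shrinks as $\ell$ grows. When the stretch is surrounded by alternating charges, it creates a fast and very concentrated lump of mass in $\rho$. Since $\rho$ is positive, the rest of the measure cannot mask this lump (Section~\ref{sec:fast}).

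\subsubsection{A further remark: Gaussian charges}
Some restriction on $\mu$ is needed in the statements above.

\begin{proposition}\label{th:gauss}
If $\mu$ is a non-degenerate Gaussian law, then $\tf_\mu$ is real analytic in $\cL_\mu$.
\end{proposition}

This is a short consequence of the estimates of Section~\ref{sec:law}, and it is proved there.

\begin{rem}\rm
We do not identify the exceptional laws in Theorem~\ref{th:main}. Our method does not cover charges with only two values, nor arbitrarily small $\gl$ for a fixed finitely supported law. The simple random walk model, whose returns occur at even times, is covered (Remark~\ref{rem:srw}).
\end{rem}

Some ingredients have known antecedents. The two-replica estimate of Section~\ref{sec:law} follows the approach of \cite{GTloc}, and we prove it again because we need uniformity in the law. Analytic dependence on the law is the counterpart of a theorem of Peres \cite{Pe} on Lyapunov exponents. Lemma~\ref{th:cross} is a form of the Bernstein--Siciak theorem on separately analytic functions \cite{Si}. The principle that a concentrated measure cannot conceal its directions is in the spirit of \cite{DPR}, although no result of that paper is used.

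\section{Decay of correlations and dependence on the charge distribution}\label{sec:law}

We write $\xi_n:=2\gl(\go_n+h)$, $\xi(i,j]:=\sum_{n=i+1}^j\xi_n$ and $\gp(t):=(1+e^{-t})/2$. After summing over its sign, an excursion $(i,j]$ has weight
\[
W_{i,j}:=K(j-i)\,\gp(\xi(i,j]).
\]
Let $Z_{i,j}$ be the partition function with renewals at $i$ and $j$, with $Z_{i,i}=1$, and let $\bP_{i,j}$ be the corresponding polymer measure. If $\nu$ is the law of $\xi_1$, we write $\tf(\nu)$ for the free energy. We call $\nu$ \emph{localized} if $\tf(\nu)>\max\{0,-\bbE\xi_1\}$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Two deterministic inequalities}

\begin{lemma}\label{th:det}
The following hold for all charges, with $C$ depending only on $K(\cdot)$.

\noindent(1) For $i<j<k$,
\begin{equation}\label{eq:insert}
Z_{i,j}Z_{j,k}\le Z_{i,k}\le C\min(j-i,k-j)^{1+\ga}Z_{i,j}Z_{j,k}.
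\end{equation}
(2) Let $i_0\le i<j\le j_0$, and let $\cA$ be an event determined by $\tau\cap(i,j)$ and by $\Delta_{i+1},\ldots,\Delta_j$. Then
\begin{equation}\label{eq:cut}
\bP_{i_0,j_0}(\cA)\le C\,UU'\,\bP_{i,j}(\cA),
\end{equation}
where
\[
U:=\sum_{i'=i_0}^{i}\frac{\gp(\xi(i',i])}{Z_{i',i}},\qquad U':=\sum_{j'=j}^{j_0}\frac{\gp(\xi(j,j'])}{Z_{j,j'}}.
\]
\end{lemma}

\begin{proof}
(1) The lower bound keeps only the trajectories through $j$. For the upper bound, add the point $j$ to each trajectory that avoids it. This map is injective, and its cost is controlled by $\gp(s+t)\le2\gp(s)\gp(t)$ and $K(s+t)\le C\min(s,t)^{1+\ga}K(s)K(t)$.

(2) Decompose according to the last renewal $i'\le i$ and the first renewal $j'\ge j$. The trajectory on $[i',j']$ is a trajectory on $[i,j]$ whose first and last excursions have been lengthened. Since $K(s)\le CK(t)$ for $s\ge t$, the total weight of $\cA$ is at most
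\[
C\sum_{i',j'}Z_{i_0,i'}\,\gp(\xi(i',i])\;Z_{i,j}\bP_{i,j}(\cA)\;\gp(\xi(j,j'])\,Z_{j',j_0}.
\]
Now use $Z_{i_0,i'}Z_{i',i}\le Z_{i_0,i}$, $\ Z_{j,j'}Z_{j',j_0}\le Z_{j,j_0}$ and $Z_{i_0,i}Z_{i,j}Z_{j,j_0}\le Z_{i_0,j_0}$.
\end{proof}

Iterating \eqref{eq:insert} dyadically gives
\begin{equation}\label{eq:fs}
0\le\tf(\nu)-\frac1N\bbE\log Z_{0,N}\le C\,\frac{\log(2N)}N.
\end{equation}
Hence $\tf_\mu(\gl,h)$ is continuous in $(\mu,\gl,h)$, and localization is an open condition.

Write $\xi^\pm(i,j]$ for the sums over $(i,j]$ of the positive and of the negative parts of the charges. Since $\gp(t)\ge e^{t^-}/2$ and $\gp(t)\le e^{t^-}$, we have
\begin{equation}\label{eq:mixed}
\frac{\gp(\xi(i,j])}{\prod_{n=i+1}^jW_{n-1,n}}\le\Big(\frac2{K(1)}\Big)^{j-i}\exp\big(-\min\{\xi^+(i,j],\xi^-(i,j]\}\big).
\end{equation}
The lower bound on $\gp$ and \eqref{eq:fs} with $N=1$ also show that
\begin{equation}\label{eq:L1}
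\min\{\bbE\xi_1^+,\bbE\xi_1^-\}>\log(2/K(1))\quad\Longrightarrow\quad\nu\text{ is localized.}
\end{equation}

\subsection{Exponential decay}
If $\nu$ is localized, then $\log Z_{0,L}$ and $\log(e^{\xi(0,L]}Z_{0,L})$ both have positive mean for large $L$. Both are bounded below by $\log(K(L)/2)$. Differentiating at $\gamma=0$, we find $\gamma\in(0,1]$ and $\eta>0$ such that
\begin{equation}\label{eq:crit}
\bbE\big[Z_{0,L}^{-\gamma}\big]\le e^{-\eta},\qquad\bbE\big[(e^{\xi(0,L]}Z_{0,L})^{-\gamma}\big]\le e^{-\eta}.
\end{equation}
The two integrands are bounded and continuous. So \eqref{eq:crit} persists, with $\eta/2$ in place of $\eta$, in a weak neighborhood of $\nu$. It also persists in a total variation ball whose radius depends only on $K(\cdot)$, $L$, $\gamma$ and $\eta$.

Define
\[
\Gamma_1:=\log Z_{0,1},\qquad\Gamma_n:=\log\frac{Z_{0,n}Z_{1,n-1}}{Z_{0,n-1}Z_{1,n}}\quad(n\ge2).
\]
The sum of the translates of the $\Gamma_n$ over all subintervals of $(0,N]$ telescopes to $\log Z_{0,N}$. Therefore
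\begin{equation}\label{eq:tele}
\frac1N\bbE\log Z_{0,N}=\sum_{n=1}^N\Big(1-\frac{n-1}N\Big)\bbE\Gamma_n.
\end{equation}

\begin{lemma}\label{th:decay}
If a probability $\nu$ satisfies \eqref{eq:crit}, then for $n\ge2$
\begin{equation}\label{eq:decay}
\bbE\Big[\frac{\gp(\xi(0,n])}{Z_{0,n}}\Big]\le Ce^{-cn},\qquad\bbE|\Gamma_n|\le Ce^{-cn},
\end{equation}
where $c$ and $C$ depend only on $K(\cdot)$, $L$, $\gamma$ and $\eta$.
\end{lemma}

\begin{proof}
Set $r_n:=W_{0,n}/Z_{0,n}\le1$, and write $n=kL+n'$ with $1\le n'\le L$. Imposing renewals at $L,2L,\ldots,kL$ gives
\[
r_n\le C\prod_{i=1}^kZ_{(i-1)L,iL}^{-1}+C\prod_{i=1}^k\big(e^{\xi((i-1)L,iL]}Z_{(i-1)L,iL}\big)^{-1}.
\]
Thus $\bbE r_n\le\bbE r_n^\gamma\le Ce^{-\eta k}$. Dividing by $K(n)$ proves the first bound.

For the second bound, consider a pair $(\tau,\tau')$ with law $\bP_{0,n}\otimes\bP_{1,n-1}$, and a pair with law $\bP_{0,n-1}\otimes\bP_{1,n}$. Let $\pi'$ and $\pi''$ be the respective probabilities that $\tau\cap\tau'=\emptyset$. Exchanging the two trajectories after their first common point shows that
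\[
Z_{0,n}Z_{1,n-1}(1-\pi')=Z_{0,n-1}Z_{1,n}(1-\pi'').
\]
Moreover $|\Gamma_n|\le C$, by \eqref{eq:insert} applied at the point $1$. Hence $|\Gamma_n|\le C(\pi'+\pi'')$, and it remains to bound $\bbE\pi'$ and $\bbE\pi''$. The same argument applies to both.

Let $\Lambda$ be the total length of the excursions of $\tau$ that are longer than $R$. The probability that $\tau$ contains a given family of disjoint excursions is at most the product of the corresponding ratios $W_{i,j}/Z_{i,j}$, and these ratios are independent. Therefore the mean of $e^{\theta\Lambda}$, over the polymer and the charges, is at most
\[
\Big(1+\sum_{k>R}e^{\theta k}\bbE r_k\Big)^n\le e^{\theta n/32},
\]
if we choose $\theta>0$ small and then $R$ large. So $\Lambda\le n/16$ outside an event of averaged probability at most $e^{-\theta n/32}$. The same holds for $\tau'$.

Place $\lfloor(n-1)/(2R)\rfloor$ disjoint blocks of $2R$ consecutive sites in $[1,n-1]$. A half-block without renewals lies inside an excursion longer than $R$. Thus, outside the two exceptional events and for large $n$, there are at least $n/(4R)$ blocks in which $\tau$ visits the first half and $\tau'$ visits the second half.

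Condition on $\tau'$ and reveal $\tau$ from left to right. Suppose that $\tau$ enters, at a point $i$, the first half of a block whose second half contains a point $j$ of $\tau'$. By the Markov property and \eqref{eq:insert}, it then visits $j$ with conditional probability at least $c_R>0$, whatever the charges are. The probability of $n/(4R)$ successive failures is at most $(1-c_R)^{n/(4R)}$, which completes the proof.
\end{proof}

\subsection{Complex charge distributions}
For a complex measure $\sigma$ with $\sigma(\R)=1$ and $\int|x|\,|\sigma|(\dd x)<\infty$, set
\begin{equation}\label{eq:series}
\tf(\sigma):=\sum_{n\ge1}\int\Gamma_n\,\dd\sigma^{\otimes n}
\end{equation}
whenever the series converges. By \eqref{eq:tele} and Lemma~\ref{th:decay}, this agrees with the free energy for localized probabilities. We write $\|\cdot\|$ for the total variation norm.

\begin{proposition}\label{th:law}
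Let $\nu$ satisfy \eqref{eq:crit}. There are $\delta,c,C>0$, depending only on $K(\cdot)$, $L$, $\gamma$ and $\eta$, such that for every $\sigma$ as above with $\|\sigma-\nu\|\le\delta$,
\[
\Big|\int\Gamma_n\,\dd\sigma^{\otimes n}\Big|\le Ce^{-cn}\qquad(n\ge2).
\]
In particular $N^{-1}\int\log Z_{0,N}\,\dd\sigma^{\otimes N}$ converges to $\tf(\sigma)$, uniformly in such $\sigma$.
\end{proposition}

\begin{proof}
For small $\delta$, the probability $|\sigma|/\|\sigma\|$ satisfies \eqref{eq:crit} with $\eta/2$. By Lemma~\ref{th:decay} the integral is at most $(1+\delta)^nCe^{-cn}$, and we decrease $\delta$ if necessary. The identity \eqref{eq:tele} holds for $\sigma$ because $\sigma(\R)=1$, and it gives the last claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{th:gauss}]
The Gaussian density of $\xi_1$ extends holomorphically to complex $(\gl,h)$ near any point of $\cL_\mu$. The extension has integral $1$ and is continuous with values in $L^1((1+|x|)\dd x)$. Each term of \eqref{eq:series} is then holomorphic in $(\gl,h)$, and the series converges uniformly near that point by Proposition~\ref{th:law}.
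\end{proof}

\begin{rem}\label{rem:smooth}\rm
For any $\mu\in\cP$, the function $(\gl,h)\mapsto\bbE\Gamma_n$ is exponentially small in $n$, locally uniformly in $\cL_\mu$. Its derivatives of order $k$ are averaged cumulants of sums of at most $n$ terms, hence they are $O(n^k)$. By interpolation, the derivatives of each fixed order are exponentially small as well. So $\tf_\mu\in C^\infty(\cL_\mu)$.
\end{rem}

\section{Analyticity and a bound on the speed}\label{sec:speed}

\subsection{Separately analytic functions}
We use the classical two-constants inequality (see \cite{Kl}). Let $\Omega\subset\C^d$ be a bounded domain and $\Omega'$ a relatively compact open subset. Let $E\subset\Omega\cap\R^d$ have positive Lebesgue measure, so that it is not pluripolar. Then there is $\vartheta>0$ such that
\begin{equation}\label{eq:two}
\sup_{\Omega'}|g|\le\big(\sup_E|g|\big)^\vartheta\quad\text{for every holomorphic $g$ on $\Omega$ with $|g|\le1$.}
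\end{equation}

\begin{lemma}\label{th:cross}
Let $f:[-u_0,u_0]\times\Omega\to\C$ be bounded, continuous, and holomorphic in the second variable. Suppose that $f(\cdot,w)$ is analytic at $0$ for every $w$ in a subset of $\Omega\cap\R^d$ of positive measure. Then $f$ extends holomorphically to a neighborhood of $(0,w)$, for every $w\in\Omega$.
\end{lemma}

\begin{proof}
For $j>1/u_0$, let $E_j$ be the set of real $w\in\Omega$ such that $f(\cdot,w)$ extends from $(-1/j,1/j)$ to a holomorphic function on $\{|u|<1/j\}$ bounded by $j$. These sets are relatively closed by Montel's theorem, and one of them has positive measure. For that $j$, expand $f(\cdot,w)$ in Chebyshev polynomials on $[-1/(2j),1/(2j)]$. The coefficients $b_n(w)$ are holomorphic and uniformly bounded on $\Omega$, and $|b_n|\le Ce^{-cn}$ on $E_j$. By \eqref{eq:two} they decay exponentially, uniformly on any $\Omega'$. The Chebyshev series then converges uniformly for $w\in\Omega'$ and $u$ in a complex neighborhood of $0$.
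\end{proof}

\subsection{The law of the local order parameter}\label{sec:rho}
Fix a point $(\gl_0,h_0)$ on the line of Theorem~\ref{th:main}. Moving along the line replaces each value $x$ of $\xi_1$ by $x^u$, where
\begin{equation}
x^u:=x+u\quad\text{if $h$ varies},\qquad x^u:=(1+u)x\quad\text{if $\gl$ varies}.
\end{equation}
Here $u=2\gl_0(h-h_0)$ in the first case and $u=\gl/\gl_0-1$ in the second.

Let $x_-<-A_0$ and $x_+>A_0$. Choose $u_0\in(0,1/2)$ such that $x_-^u<-A_0$ and $x_+^u>A_0$ for $|u|\le u_0$, and set
\[
\nu_u:=\tfrac12\big(\delta_{x_-^u}+\delta_{x_+^u}\big).
\]
These laws are localized by \eqref{eq:L1}. By compactness, the constants in Lemma~\ref{th:decay} and Proposition~\ref{th:law} can be taken uniform in $|u|\le u_0$.

Let $Y_{j,N}(u):=\bP_{0,N}(\Delta_j=1)$, computed with $\xi_j=x_-^u$ and with all other charges IID of law $\nu_u$. Let $\rho_u^N$ be the average over $j\in\{1,\ldots,N\}$ of the laws of $Y_{j,N}(u)$. For $z\in\R$ define
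\[
D(u,z):=\frac{\dd}{\dd t}\tf\big((1-t)\nu_u+t\delta_{z^u}\big)\Big|_{t=0},\qquad w(u,z):=\exp(x_-^u-z^u)-1.
\]
By Proposition~\ref{th:law} and Cauchy's formula, $D$ is well defined and continuous.

\begin{lemma}\label{th:rho}
For $|u|\le u_0$, the measures $\rho_u^N$ converge weakly to a probability $\rho_u$ on $[0,1]$, which is weakly continuous in $u$. With $G_u(w):=\int\log(1+wy)\,\rho_u(\dd y)$, we have
\begin{equation}\label{eq:D}
D(u,z)=G_u(w(u,z))-\tfrac12G_u(w(u,x_+)).
\end{equation}
\end{lemma}

\begin{proof}
Changing $\xi_j$ from $x_-^u$ to $z^u$ multiplies $Z_{0,N}$ by $1+w(u,z)Y_{j,N}(u)$. Hence the derivative at $t=0$ of $N^{-1}\bbE\log Z_{0,N}$, under the law $(1-t)\nu_u+t\delta_{z^u}$, is the right-hand side of \eqref{eq:D} with $\rho_u^N$ in place of $\rho_u$. By Proposition~\ref{th:law} this derivative converges to $D(u,z)$.

Since $w(u,x_-)=0$, every subsequential limit of $\rho_u^N$ satisfies
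\begin{equation}\label{eq:GD}
G_u(w(u,z))=D(u,z)-D(u,x_-)\qquad(z\in\R).
\end{equation}
This determines $G_u$ on $(-1,\infty)$, hence the moments of the limit, and so the limit is unique. Weak continuity follows in the same way from the continuity of $D$.
\end{proof}

\subsection{The speed bound}
Let $\cE$ be the set of parameters $(a,p)$ such that $(\gl_0,h_0)\in\cG_\mu$ and the restriction of $\tf_\mu$ to the line is analytic at $(\gl_0,h_0)$. It is a Borel set, by \eqref{eq:fs} and Montel's theorem.

\begin{proposition}\label{th:speed}
Suppose that $\cE$ has positive measure. Then there are $x_-<-A_0$, $x_+>A_0$, $r\in(0,u_0)$ and $V<\infty$ with the following property. For every $\theta\in\R$, the function $\phi_\theta(u):=\int e^{i\theta y}\rho_u(\dd y)$ extends holomorphically to a neighborhood of the disc $\{|u|\le r\}$, and on this disc
\begin{equation}\label{eq:speed}
|\phi_\theta(u)|\le\exp\big(V|\theta|\,|\Imag u|\big).
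\end{equation}
\end{proposition}

For a measure that is translated at speed $v$, the bound \eqref{eq:speed} holds exactly when $|v|\le V$. This explains the terminology.

\begin{proof}
Set $x_i:=2\gl_0(a_i+h_0)$. By Fubini's theorem we can fix the values $x_i$, $i\ne2$, so that the following holds. For every $z$ in a set $\mathcal Z\subset(x_1,x_3)$ of positive measure, the set $E_z$ of weights $p$ that give a point of $\cE$ with $x_2=z$ has positive measure. We take $x_-:=x_1$ and $x_+:=x_m$.

\smallskip\noindent\emph{Step 1: the localized weights are connected.}
Fix $z\in\mathcal Z$ and let $p^*:=(\frac12,0,\ldots,0,\frac12)$. We claim that any $p$ for which $\sum_ip_i\delta_{x_i}$ is localized can be joined to $p^*$ by a path of such weights in the closed simplex.

First move the mass of the interior atoms to $x_-$ and $x_+$, keeping the mean fixed. Since $\log Z_{0,N}$ is convex in each charge, the free energy does not decrease, so the law stays localized. We arrive at a law $q\delta_{x_-}+(1-q)\delta_{x_+}$. Now $Z_{0,N}$ is non-increasing in each charge, while $e^{\xi(0,N]}Z_{0,N}$ is non-decreasing. So $\tf$ is non-decreasing in $q$ and $\tf+\bbE\xi_1$ is non-increasing in $q$. The localized values of $q$ thus form an interval, which contains $1/2$. This proves the claim.

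\smallskip\noindent\emph{Step 2: continuation in the weights.}
Join a density point of $E_z$, chosen in $E_z$, to $p^*$ by such a path. Use \eqref{eq:crit} and Proposition~\ref{th:law} at each point of the path, and then compactness. We obtain a bounded connected neighborhood $\Omega$ of the path in the complex hyperplane $\{\sum_i p_i=1\}$ such that
\[
(u,p)\mapsto\tf\Big(\sum_ip_i\delta_{x_i^u}\Big)
\]
is bounded and continuous for small real $u$ and $p\in\Omega$, and holomorphic in $p$. For $p\in E_z\cap\Omega$ it is analytic at $u=0$. By Lemma~\ref{th:cross} it is jointly holomorphic near $(0,p^*)$. Differentiating at $p^*$ in the direction of the second atom, we find that $D(\cdot,z)$ is analytic at $0$. This holds for every $z\in\mathcal Z$.

\smallskip\noindent\emph{Step 3: continuation in the value of the atom.}
Formula \eqref{eq:D} extends $D(u,\cdot)$ holomorphically to the rectangle
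\[
\{z\in\C:\ x_--1<\operatorname{Re}z<x_++1,\ |\Imag z|<1\},
\]
because $1+w(u,z)$ stays in a compact subset of $\C\setminus(-\infty,0]$ there. The extension is bounded and continuous in $(u,z)$. By Step 2 and Lemma~\ref{th:cross}, $D$ is jointly holomorphic near $(0,x_-)$.

The map $(u,z)\mapsto(u,w(u,z))$ is biholomorphic near $(0,x_-)$ and sends this point to $(0,0)$. By \eqref{eq:GD}, the function $G_u(w)$ is therefore jointly holomorphic near $(0,0)$. The coefficient of $w^k$ in $G_u(w)$ is $(-1)^{k-1}k^{-1}\int y^k\rho_u(\dd y)$. So Cauchy's estimates give $r$ and $B$ such that the $k$-th moment of $\rho_u$ extends holomorphically to a neighborhood of $\{|u|\le2r\}$, with modulus at most $B^k$, for every $k$. Summing the exponential series, we get
\[
|\phi_\theta(u)|\le e^{B|\theta|}\qquad(|u|\le2r).
\]
On the real diameter we have $|\phi_\theta|\le1$. In each half of the disc of radius $2r$, the harmonic measure of the semicircle, seen from a point with $|u|\le r$, is at most $C|\Imag u|/r$. The maximum principle for $\log|\phi_\theta|$ now gives \eqref{eq:speed}.
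\end{proof}

The speed bound limits the mass that $\rho_u$ can carry along a steep line.

\begin{lemma}\label{th:tube}
Assume the conclusion of Proposition~\ref{th:speed}. Let $|u_1|\le r/4$, $y_1\in\R$, $|v|\ge V+1$, $0<T\le r/4$ and $\gep>0$. Then
\begin{equation}\label{eq:tube}
\int_{-r/2}^{r/2}\dd u\;e^{-\frac{(u-u_1)^2}{2T^2}}\int\rho_u(\dd y)\,e^{-\frac{(y-y_1-v(u-u_1))^2}{2\gep^2}}\le C\big(\gep+e^{-c/T^2}\big),
\end{equation}
where $c$ and $C$ depend only on $r$.
\end{lemma}

\begin{proof}
Writing the second Gaussian as a Fourier integral, we see that the left-hand side equals
\[
\frac\gep{\sqrt{2\pi}}\int_\R e^{-\gep^2\theta^2/2-i\theta y_1}J(\theta)\,\dd\theta,\qquad
J(\theta):=\int_{-r/2}^{r/2}e^{-\frac{(u-u_1)^2}{2T^2}-i\theta v(u-u_1)}\phi_\theta(u)\,\dd u.
\]
Shift the contour in $J(\theta)$ to $\Imag u=-T\operatorname{sign}(\theta v)$. On the new contour, including its two vertical sides, \eqref{eq:speed} gives
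\[
\big|e^{-i\theta v(u-u_1)}\phi_\theta(u)\big|\le e^{-|\theta||\Imag u|}.
\]
The horizontal part contributes at most $CTe^{-|\theta|T}$. The vertical sides, on which $|\operatorname{Re}u-u_1|\ge r/4$, contribute at most $Ce^{-c/T^2}$. Integrating over $\theta$ proves \eqref{eq:tube}.
\end{proof}

\section{Rare stretches and fast curves}\label{sec:fast}

We keep the setting of \S~\ref{sec:rho}, with arbitrary $x_-<-A_0$ and $x_+>A_0$. We show that $\rho_u$ does carry a large mass along steep curves.

\begin{proposition}\label{th:fast}
For every $\delta\in(0,u_0)$ there are $c,C>0$ and smooth functions $Q_n:[-u_0,u_0]\to[0,1]$, $n\ge2$, such that
\begin{enumerate}
\item $|Q_n(\delta)-Q_n(-\delta)|\ge1/2$;
\item $|Q_n''|\le Cn^2$;
\item for every $|u|\le u_0$,
\[
\rho_u\big(\{y:\ |y-Q_n(u)|\le C\,25^{-n}\}\big)\ge c\,4^{-n}.
\]
\end{enumerate}
\end{proposition}

\subsection{A stretch that crosses the interface all at once}
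Set $A:=-x_-$. For a large integer $\ell$, let $k:=\lceil e^{\ell A/(1+\ga)}\rceil$. The \emph{core} is the following word on $(-k,\ell+k]$: the charge is $x_-^u$ on the block $(0,\ell]$ and $x_+^u$ elsewhere. For $j\in\{1,\ldots,\ell\}$ put
\[
q_j(u):=\bP_{-k,\ell+k}(\Delta_j=1).
\]
One of the two values $u=\pm\delta$, which we call $u'$, satisfies $-x_-^{u'}=A-\delta'$ with $\delta'>0$. The other one, $u''$, satisfies $-x_-^{u''}=A+\delta'$.

\begin{lemma}\label{th:flip}
We have
\[
\lim_{\ell\to\infty}\ \min_{1\le j\le\ell}\ \big(q_j(u')+1-q_j(u'')\big)=0.
\]
\end{lemma}

\begin{proof}
More generally, give the block the charge $-s<0$ and the other sites a charge $x\ge1$. Let $Z(s)$ be the partition function on $(-k,\ell+k]$. We claim that, uniformly in $s$ and $x$,
\begin{equation}\label{eq:Zs}
\log Z(s)=-(1+\ga)\log k+\ell\,(s-A)^++O(\log\ell).
\end{equation}
For the lower bound, keep either a single upper excursion, or three excursions with the block below and the rest above. This gives
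\[
Z(s)\ge\max\big\{K(2k+\ell)/2,\ K(k)^2K(\ell)e^{\ell s}/8\big\},
\]
which suffices because $k^{1+\ga}$ is comparable to $e^{\ell A}$.

For the upper bound, note first that the partition function of $n$ consecutive charges equal to $x$ is at most
\begin{equation}\label{eq:hom}
\sum_{i\ge1}\gp(1)^i\,\bP(\tau_i=n)\le C\sum_{i\ge1}\gp(1)^i\,i\,(n/i)^{-1-\ga}\le Cn^{-1-\ga}.
\end{equation}
Here we used that one of the $i$ jumps has length at least $n/i$, and that $\gp(1)<1$. We distinguish three kinds of trajectories.

(a) There is a renewal at some $j\in[0,\ell]$. Apply \eqref{eq:insert} at the points $0$ and $\ell$, then \eqref{eq:hom} and $Z_{0,j}Z_{j,\ell}\le e^{\ell s}$. The total weight is at most $C\ell^{3+2\ga}k^{-2-2\ga}e^{\ell s}$.

(b) There is no such renewal, and the excursion that covers the block is an upper one. The weight does not depend on the charges of the block, so we may replace them by $x$. By \eqref{eq:hom} the total is at most $Ck^{-1-\ga}$.

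(c) There is no such renewal, and the block is covered by a lower excursion $(-i,\ell+i']$ with $1\le i,i'\le k$. By \eqref{eq:hom} the total weight is at most
\[
Ce^{\ell s}\Big(\sum_{i=1}^k(1+k-i)^{-1-\ga}e^{-i}\Big)^2\le Ck^{-2-2\ga}e^{\ell s}.
\]
This proves \eqref{eq:Zs}.

The function $\log Z(s)$ is convex, and its derivative is the mean number of monomers of the block that lie below the interface. We compare this derivative with the slopes on $[A-\delta',A]$ for $x=x_+^{u'}$, and on $[A,A+\delta']$ for $x=x_+^{u''}$. By \eqref{eq:Zs},
\[
\sum_{j=1}^\ell q_j(u')\le\frac{C\log\ell}{\delta'},\qquad\sum_{j=1}^\ell q_j(u'')\ge\ell-\frac{C\log\ell}{\delta'}.
\]
Averaging over $j$ gives the result.
\end{proof}

\subsection{Screening by alternating charges: proof of Proposition~\ref{th:fast}}
On each side of the core we attach a \emph{zone} of $n$ charges that alternate between $x_-^u$ and $x_+^u$. The resulting word occupies the interval $(i_n,j_n]:=(-k-n,\ell+k+n]$. For a site $j\in\{1,\ldots,\ell\}$, still to be chosen, set
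\[
Q_n(u):=\bP_{i_n,j_n}(\Delta_j=1).
\]

\smallskip\noindent\emph{Proof of (1).}
Apply \eqref{eq:cut} to the core, viewed inside $(i_n,j_n]$. The sums $U$ and $U'$ involve only alternating charges. By \eqref{eq:mixed} each of them is at most
\[
\sum_{i\ge0}(2/K(1))^ie^{-A_0\lfloor i/2\rfloor},
\]
which is finite by \eqref{eq:A0}. Hence $Q_n(u')\le Cq_j(u')$ and $1-Q_n(u'')\le C(1-q_j(u''))$, with $C$ independent of $\ell$, $j$ and $n$. By Lemma~\ref{th:flip} we can choose $\ell$ and $j$ so that (1) holds for all $n$. From now on $\ell$, $k$ and $j$ are fixed, and constants may depend on them.

\smallskip\noindent\emph{Proof of (2).}
The energy is affine in $u$, and its derivative in $u$ is a random variable bounded by $Cn$. The second derivative $Q_n''$ is the joint cumulant of $\Delta_j$ and two copies of this variable. This gives (2).

\smallskip\noindent\emph{Proof of (3).}
Each zone has $n-1$ interior points. Let $\cA$ be the event that, in at least one of the two zones, $\tau$ misses at least half of the interior points. On $\cA$, at least $(n-1)/4$ missed points of that zone have the same parity. They give disjoint pairs of adjacent charges of opposite signs, each pair lying inside one excursion.

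Compare the weight of a renewal set in $\cA$ with the weight of the set that contains every point. By \eqref{eq:mixed}, applied to each excursion, the ratio is at most $(2/K(1))^{j_n-i_n}e^{-A_0(n-1)/4}$. There are at most $2^{j_n-i_n}$ renewal sets. By the choice \eqref{eq:A0} of $A_0$,
\begin{equation}\label{eq:A}
\bP_{i_n,j_n}(\cA)\le C\Big(\frac4{K(1)}\Big)^{2n}e^{-A_0n/4}=C\,25^{-n}.
\end{equation}

Now embed the word in any larger interval $(i',j']$, whose remaining charges are IID with law $\nu_u$. We use \eqref{eq:cut} again. This time $U$ and $U'$ depend only on the random charges. They are independent, and their means are bounded by Lemma~\ref{th:decay}. Therefore
\begin{equation}\label{eq:Abis}
\bbE\,\bP_{i',j'}(\cA)\le C\,25^{-n},
\end{equation}
uniformly in $i'$, $j'$ and $u$.

Sample two independent trajectories from $\bP_{i',j'}$ and $\bP_{i_n,j_n}$. If neither belongs to $\cA$, they have a common renewal in the interior of each zone. On the event that such common renewals exist, exchange the two trajectories between the outermost ones. This involution preserves the event and the product measure, and it exchanges the two values of $\Delta_j$. So \eqref{eq:A} and \eqref{eq:Abis} give
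\[
\bbE\,\big|\bP_{i',j'}(\Delta_j=1)-Q_n(u)\big|\le C\,25^{-n}.
\]
By Markov's inequality, the difference is at most $2C\,25^{-n}$ with probability at least $1/2$.

Finally, consider a site of $\{1,\ldots,N\}$ at distance at least $j_n-i_n$ from both ends. In the definition of $\rho^N_u$ this site is given the charge $x_-^u$. With probability $2^{-(2n+2k+\ell-1)}=c\,4^{-n}$, the charges around it reproduce our word, with this site in position $j$. Thus $\rho_u^N$ gives mass at least $c\,4^{-n}(1-o(1))$, as $N\to\infty$, to the closed interval in (3). This lower bound passes to the weak limit. \qed

\subsection{Proof of Theorem~\ref{th:main}}
The points of the line that lie in $\cG_\mu$ and at which the restriction of $\tf_\mu$ is analytic form an open subset of the line. It is therefore enough to show that $\cE$ has measure zero for each $(\gl_0,h_0)$ in a countable dense subset of the line.

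Suppose that $\cE$ has positive measure, and take $x_\pm$, $r$ and $V$ from Proposition~\ref{th:speed}. Choose $\delta\le r/4$ with $1/(4\delta)\ge V+1$, and let $Q_n$ be given by Proposition~\ref{th:fast}. By (1) and the mean value theorem, there is $u_n\in(-\delta,\delta)$ such that $v_n:=Q_n'(u_n)$ satisfies $|v_n|\ge V+1$. For large $n$ we apply Lemma~\ref{th:tube} with
\[
u_1=u_n,\qquad y_1=Q_n(u_n),\qquad v=v_n,\qquad\gep=25^{-n},\qquad T=5^{-n}/n.
\]
If $|u-u_n|\le T$, then (2) gives
\[
|Q_n(u)-Q_n(u_n)-v_n(u-u_n)|\le Cn^2T^2=C\gep.
\]
By (3), the inner integral in \eqref{eq:tube} is then at least $c\,4^{-n}$. The integrand is non-negative for all other $u$, so the left-hand side of \eqref{eq:tube} is at least $c\,4^{-n}T$. We obtain
\[
c\,\frac{20^{-n}}n\le C\,25^{-n}\qquad\text{for all large }n,
\]
which is impossible. This proves the first statement.

The second statement follows by applying the first one to the lines on which $\gl$ is a fixed rational number. Indeed, $\cG_\mu$ is open, and so is the set of points at which $\tf_\mu$ is analytic. \qed

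\begin{rem}\label{rem:srw}\rm
For the simple random walk with one charge per step, group the steps in pairs. This gives our model with $K(n)$ equal to the probability of a first return at time $2n$, and with $\xi_n=2\gl(\go_{2n-1}+\go_{2n}+2h)$. Theorem~\ref{th:main} holds for this model with the same formula for $A_0$.

Indeed, the law of $\xi_1$ is polynomial in $p$, and Step 1 of Proposition~\ref{th:speed} applies to each $\go_n$ separately. When $\go_1$ takes the two extreme values with equal probability, \eqref{eq:L1} still applies. In Lemma~\ref{th:rho} one fixes the charge of a single step and averages over all steps. In Section~\ref{sec:fast} one builds the word from pairs of equal charges. Then $4^{-n}$ becomes $16^{-n}$ and $25^{-n}$ becomes $10^{-4n}$. With $T=10^{-2n}/n$, the final inequality reads $c\,1600^{-n}/n\le C\,10^{-4n}$, which is again impossible.
\end{rem}

\subsection{Proof of Theorem~\ref{th:generic}}
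Fix rational numbers $\gl_0>0$ and $h_0$, and $j\in\N$. The set
\[
\mathcal O:=\{\mu\in\cP:\ (\gl_0,h_0)\in\cL_\mu\}
\]
is open. Let $\mathcal F$ be the set of $\mu\in\mathcal O$ such that $\tf_\mu(\gl_0,\cdot)$ extends from $(h_0-1/j,h_0+1/j)$ to a holomorphic function on $\{|h-h_0|<1/j\}$ bounded by $j$. By \eqref{eq:fs} and Montel's theorem, $\mathcal F$ is closed in $\mathcal O$.

We claim that $\mathcal F$ has empty interior. Any non-empty open subset of $\mathcal O$ contains a finitely supported law. After adding two distant atoms of sufficiently small mass, we may assume that this law has $m\ge3$ atoms and that $(\gl_0,h_0)\in\cG_\mu$. All laws with nearby parameters $(a,p)$ belong to the same open set and satisfy the same condition. By Theorem~\ref{th:main}, almost none of them belongs to $\mathcal F$. This proves the claim, and so $\mathcal F$ is nowhere dense.

If $\tf_\mu$ is analytic at some point of $\cL_\mu$, then $\mu$ belongs to one of the countably many sets $\mathcal F$. Baire's theorem concludes the proof. \qed

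\end{document}
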